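\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\def\etal{\emph{et~al.}}
\def\EMPH#1{\textbf{\emph{#1}}}
\newcommand{\ul}{\underline}

\begin{document}

\title{Sublinear Dynamic Matching for Planar Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \emph{dynamic maximum matching} problem, a graph undergoes edge insertions and deletions, and the exact size of a maximum matching must be reported after each of them. For planar graphs, even bipartite ones, it has been open whether one can beat a linear-time search for an augmenting path after every update.

We give a deterministic algorithm for $n$-vertex planar bipartite graphs with $\tilde O(\sqrt n)$ amortized update time. No embedding is fixed, and any update that keeps the graph planar is allowed. The algorithm replaces subgraphs by emulators built from unit-Monge matrices. We show that a subgraph whose boundary lies on at most two faces has an emulator of size linear in its boundary, and that two such emulators can be combined in near-linear time.
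\end{abstract}

\section{Introduction}

Maximum matching is a central problem in graph algorithms, and in planar bipartite graphs it can be solved in near-linear time~\cite{BKMNW}. The \emph{dynamic} problem is to maintain the size of a maximum matching while edges are inserted and deleted. One asks for the size because a single update may change $\Omega(n)$ edges of the matching itself. The obvious solution looks for an augmenting path after each update, which takes $O(n)$ time in a planar graph.

For general graphs, algebraic algorithms achieve update time $O(n^{1.407})$~\cite{San,BNS}, which is of no help when the graph is sparse. In planar graphs a $(1+\varepsilon)$-approximation can be maintained in constant time per update~\cite{PS}. For the exact problem, Abboud and Dahlgaard~\cite{AD} pointed out that the augmenting-path bound is the best known even in planar graphs. To our knowledge it has not been improved since.

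Other exact problems on planar graphs do have sublinear update time. Distances~\cite{FR} and undirected minimum $st$-cuts~\cite{INSW} take $\tilde O(n^{2/3})$ time\footnote{Throughout, $\tilde O(\cdot)$ suppresses factors polylogarithmic in $n$.} per operation, and reachability under a fixed embedding takes $\tilde O(\sqrt n)$~\cite{DS}. The existence of a \emph{perfect} bipartite matching reduces to negative cycle detection in the dual~\cite{MN}, where similar techniques apply~\cite{Kar21,Kar24}. That reduction needs to know which vertices are matched. For a maximum matching this set is unknown, and one faces a flow problem with linearly many sources and sinks.

\paragraph*{Our results.}
We obtain the first sublinear bound for planar bipartite graphs. It equals the size of a planar separator, up to logarithmic factors.

\begin{theorem}\label{T:main}
Let $G$ be an initially edgeless graph on $n$ vertices, each colored black or white. There is a deterministic algorithm that maintains the size of a maximum matching of $G$ in $\tilde O(\sqrt n)$ amortized time per update, after $\tilde O(n)$-time initialization. An update deletes any edge, or inserts any black--white edge that keeps $G$ planar.
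\end{theorem}

Dominoes placed on a set of grid cells form a matching in the adjacency graph of the cells. Hence the theorem applies to regions of any shape, with any number of holes.

\begin{corollary}
The maximum number of dominoes that fit in an initially empty set of at most $n$ grid cells can be maintained in $\tilde O(\sqrt n)$ amortized time per insertion or deletion of a cell.
\end{corollary}

Our method does not cover non-bipartite planar graphs.

\paragraph*{Techniques.}
We start from the distance emulators of Chang, Gawrychowski, Mozes, and Weimann~\cite{CGMW}, which build on the encoding of Abboud \etal~\cite{AGMW}. Their key idea is that $s$ consecutive rows of a unit-Monge matrix distinguish only $O(s)$ classes of columns. These rows can therefore be routed through $O(s)$ representative columns, and the reduced instance can be treated recursively. Related recursions appear in the multiplication algorithms of Tiskin~\cite{Tis} and of Gawrychowski, Gorbachev, and Kociumaka~\cite{GGK}. We use the idea to emulate matchings instead of distances, and to glue emulators without expanding them.

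Let $H$ be a plane bipartite graph of maximum degree three. A \EMPH{dart} is one of the two ends of an edge. For a set $X$ of darts at a vertex $v$, put
\[
f_v(X)=\min(1,|X|)\ \text{ if $v$ is black},\qquad f_v(X)=\min(1,\deg v-|X|)\ \text{ if $v$ is white}.
\]
Selecting both darts of an edge makes its black end pay for covering it, and selecting neither makes its white end pay. The minimum of $\sum_v f_v$ over all selections of edges is thus the size of a minimum vertex cover. By K\H{o}nig's theorem this is the size of a maximum matching.

The \EMPH{boundary} of a vertex set $S$ consists of the darts at $S$ of the edges leaving $S$. For a subset $X$ of the boundary, let $f_S(X)$ be the minimum of $\sum_{v\in S}f_v$ when $X$ is selected together with any set of edges of $H[S]$. We call $S$ a \EMPH{piece} if $H[S]$ is connected and the boundary lies in at most two faces of $H[S]$, its \EMPH{holes}. Section~\ref{S:emu} defines a representation of $f_S$, which we call an \EMPH{emulator}, and proves the following.

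\begin{lemma}\label{L:main}
An emulator of a piece with $c$ boundary darts takes $O(c+1)$ space, and an emulator of a single vertex can be built in constant time. Suppose that a piece is the disjoint union of two pieces with $K$ boundary darts in total. Then its emulator can be computed from theirs in $O(K\log^5K)$ time.
\end{lemma}

With one hole, $f_S$ turns out to be determined by a unit-Monge matrix, regardless of how many vertices of $S$ stay unmatched. Up to translation, the functions that arise are the rank functions of Postnikov's positroids~\cite{Pos}. The structural facts of Section~\ref{SS:circ} are essentially known from the work of Lam and Postnikov~\cite{LP}.

A piece with two holes can be cut open along a seam, but the seam may be much longer than the boundary. We unroll the piece into a periodic strip, truncate the periodic permutation that describes the strip, and roll it up again with a short seam. Periodic permutations have been used earlier in string comparison~\cite{GZT}. Section~\ref{S:dyn} applies Lemma~\ref{L:main} to a dynamic hierarchy of pieces with $O(\sqrt n)$ boundary darts each.

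\section{Emulators from Unit-Monge Matrices}\label{S:emu}

\subsection{Circular functions}\label{SS:circ}

Place the elements of $\Omega=\{1,\dots,k\}$ clockwise on a circle. \EMPH{Gap} $i$ lies between elements $i$ and $i+1$, and gap $0$ is gap $k$. An \EMPH{interval} is a set of cyclically consecutive elements, possibly $\emptyset$ or $\Omega$. We write $(a,b]$ for the interval from gap $a$ clockwise to gap $b\ne a$. Every other set splits into maximal intervals $(a,b]$. These gaps $a$ are its \EMPH{starts} and these gaps $b$ are its \EMPH{ends}.

Let $f:2^\Omega\to\mathbb Z$ be submodular. A \EMPH{base} of $f$ is a vector $x\in\mathbb R^\Omega$ with $x(X)\le f(X)-f(\emptyset)$ for all $X$, and with equality for $X=\Omega$. By Edmonds' greedy theorem~\cite{Edm}, for every chain of sets some base attains equality on the whole chain. We call $f$ \EMPH{circular} if the constraints for intervals, including the equation, imply all the others.

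Let $\bar f(X)=f(X)-f(\emptyset)-(f(\Omega)-f(\emptyset))\cdot[1\in X]$, so that $\bar f(\emptyset)=\bar f(\Omega)=0$. The \EMPH{gap matrix} of $f$ is $D[a,b]=\bar f((a,b])$, with $D[a,a]=0$. The \EMPH{density} of $f$ is
\[
P[i,j]=D[i-1,j-1]+D[i,j]-D[i-1,j]-D[i,j-1]\qquad(i\ne j),
\]
with zero diagonal. Write $\mu_i(X)=f(X+i)-f(X)$. If $W$ is the set of elements strictly between $i$ and $j$ in clockwise order, then
\[
P[i,j]=\mu_i(W)-\mu_i(W+j)=\mu_j(W)-\mu_j(W+i)\ge0 .
\]
So row $i$ and column $i$ of $P$ both sum to $\mu_i(\emptyset)-\mu_i(\Omega-i)=D[i-1,i]+D[i,i-1]$, the \EMPH{width} of $i$. An element is \EMPH{unit} if its width is at most one, and $f$ is unit if all its elements are. In that case $P$ is a partial permutation matrix, which is the form of the unit-Monge property we use.

Summing $P$ over a rectangle gives the Monge inequality
\begin{equation}\label{E:monge}
D[a,b]+D[a',b']\ \ge\ D[a,b']+D[a',b]\qquad\text{for gaps $a,a',b,b'$ in cyclic order.}
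\end{equation}
Its cases $a'=b$ and $b'=a$ give the triangle inequality. Summing over a triangle gives, for every interval $J$,
\begin{equation}\label{E:tele}
f(J)=f(\emptyset)+\sum_{i\in J}\mu_i(\emptyset)-\sum_{i\text{ before }j\text{ in }J}P[i,j].
\end{equation}

\begin{lemma}\label{L:circ}
(a) A submodular $f$ is circular if and only if, for all $X$, the value $\bar f(X)$ is the minimum $D$-cost of a perfect matching from the starts of $X$ to the ends of $X$.

(b) Every integer matrix $D$ with zero diagonal and nonnegative density is the gap matrix of a circular function. Equivalently, one may prescribe $f(\emptyset)$, all $\mu_i(\emptyset)$, and any nonnegative integer density in which row $i$ and column $i$ have equal sums for all $i$.
\end{lemma}

\begin{proof}
We may assume $f=\bar f$. A vector with $x(\Omega)=0$ has the form $x_i=p(i)-p(i-1)$ for a \emph{potential} $p$ on the gaps. The interval constraints say that $p$ is \emph{feasible}, that is, $p(b)-p(a)\le D[a,b]$. Let $Q$ be the polytope of these vectors $x$. By linear programming duality and the triangle inequality, $\max_{x\in Q}x(X)$ is the cost of the cheapest matching. Every base is in $Q$. By the greedy theorem, every point of $Q$ is a base exactly when this maximum equals $f(X)$ for all $X$. This proves (a).

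In (b), nonnegative density implies \eqref{E:monge}. Hence $D[a,\cdot]$ is feasible and $\max_{x\in Q}x((a,b])=D[a,b]$. Two sets \emph{cross} if they intersect and their union is not $\Omega$. Fujishige~\cite{Fuj} proved that if a family is closed under unions and intersections of crossing sets, and a function on it is submodular on crossing sets, then its base constraints define either the empty set or the base polyhedron of a submodular function. By \eqref{E:monge} this applies to intervals. So $X\mapsto\max_{x\in Q}x(X)$ is submodular, and it is circular by (a). For the second form, define the values on intervals by \eqref{E:tele}. Equal row and column sums make the value on $\Omega$ independent of its first element.
\end{proof}

\begin{lemma}\label{L:closed}
The following operations preserve circularity:
(i) adding a linear function;
(ii) merging consecutive elements into one;
(iii) adding two functions whose ground sets are complementary intervals;
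(iv) replacing $f$ by $g(X)=\min(f(X),f(X+e))$ on $\Omega-e$;
(v) fixing an element to be in, or out of, the argument.
\end{lemma}

\begin{proof}
All five preserve submodularity. Part (i) translates the bases, and (ii) follows from Lemma~\ref{L:circ}(a). In (iii), the constraints for the two ground sets add up to the constraint for $\Omega$, so both are tight. An interval of one summand is an interval of $\Omega$, either alone or together with the other ground set. So the interval constraints of both summands hold.

For (iv), let $t$ be the point of $[\mu_e(\Omega-e),\mu_e(\emptyset)]$ closest to $0$. Subtracting $t\cdot[e\in X]$ from $f$ changes $g$ only by a constant, so assume $t=0$. Then $g(\emptyset)=f(\emptyset)$ and $g(\Omega-e)=f(\Omega)$. Let $x$ satisfy the interval constraints of $g$, and set $x_e=0$. For every interval $J$ we have $x(J)\le g(J-e)-g(\emptyset)\le f(J)-f(\emptyset)$. So $x$ is a base of $f$, and hence of $g$. Part (v) is (iv) after adding a large linear term.
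\end{proof}

Merging adds up the corresponding rows and columns of the density. The density of a sum is the union of the two densities. Reversing the cyclic order transposes the density.

\paragraph{Encoding.}
We store a circular function as $f(\emptyset)$, the values $\mu_i(\emptyset)$, and the nonzero entries of $P$. Put
\[
\rho(i)=\sum_{j\ne i\pm1}P[i,j],\qquad \|f\|=k+\sum_i\min(\rho(i),k).
\]
There are at most $2\|f\|$ nonzero entries, and $\|f\|=O(k)$ if all but $O(1)$ elements are unit. By \eqref{E:tele}, the value on an interval is a two-dimensional range sum. It takes $O(\log\|f\|)$ time after $O(\|f\|\log\|f\|)$ preprocessing. Conversely, the encoding can be recovered from $O(\|f\|\log\|f\|)$ values on intervals. Indeed, $\mu_i(W)$ is nonincreasing as the interval $W$ grows clockwise from $i$, and binary search finds the places where it drops.

\subsection{The disk case}

Let $\Pi$ be a family of disjoint singletons and pairs, called \EMPH{blocks}. Let $U$ be their union, and call the remaining elements \EMPH{survivors}. \EMPH{Eliminating} $\Pi$ gives the submodular function
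\[
(f/\Pi)(X)=\min\{f(X\cup Y): Y\text{ is a union of blocks}\},\qquad X\subseteq\Omega\setminus U .
\]
Considering an optimal $Y$ for $X$ and one for $X+i$ shows that its marginals $\mu'_i$ satisfy
\begin{equation}\label{E:marg}
\mu_i(X\cup U)\le\mu_i'(X)\le\mu_i(X).
\end{equation}
In particular, widths do not grow.

A \EMPH{zone} for $\Pi$ is a linearly ordered interval $I\supseteq U$ of unit elements in which the elements between the two members of any pair form a union of blocks. If a zone exists, the blocks can be removed from the inside out, so $f/\Pi$ is circular by Lemma~\ref{L:closed}.

\begin{lemma}\label{L:elim}
Given a circular $f$, a family $\Pi$, and a zone for $\Pi$, the encoding of $f/\Pi$ can be computed in $O(\|f\|\log^3\|f\|)$ time.
\end{lemma}

\paragraph{Choosing representatives.}
Number the elements so that the zone is $I=\{1,\dots,s\}$. Gaps $0,\dots,s$ are \emph{inner} and gaps $s+1,\dots,k-1$ are \emph{outer}. We construct a circular function $g$ with $\|g\|=O(s)$ that stands in for $f$. If there are no outer gaps, take $g=f$.

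Otherwise \emph{mark} the elements $s+1$ and $k$, and every element outside $I$ that shares a nonzero entry of $P$ with an element of $I$. At most $2s+2$ elements are marked, and they cut the outer gaps into \emph{runs}. If $a$ and $\hat a$ lie in one run, then neither $D[a,v]-D[\hat a,v]$ nor $D[v,a]-D[v,\hat a]$ depends on the inner gap $v$. This is the column compression of Chang \etal

Compression alone is not enough, because the entries between outer gaps may still carry a large density. We flatten these entries. Let
\[
D^\uparrow[a,b]=D[a,k]+D[s,b]-D[s,k],\qquad D^\downarrow[a,b]=D[a,s]+D[k,b]-D[k,s].
\]
Obtain $\tilde D$ from $D$ by using $D^\uparrow[a,b]$ for outer gaps $a<b$ and $D^\downarrow[a,b]$ for outer gaps $a>b$. By \eqref{E:monge}, $\tilde D\ge D$. Note that $\tilde D=D^\uparrow$ on all of $s\le a<b\le k$, and $\tilde D=D^\downarrow$ on all of $s\le b<a\le k$.

The density of $\tilde D$ therefore equals $P$ in the rows and columns of $I$. Elsewhere it vanishes, except at $(i,i+1)$ and $(i+1,i)$, where it equals $D^\uparrow[i,i]$ and $D^\downarrow[i,i]$. These are nonnegative by the triangle inequality. By Lemma~\ref{L:circ}(b), $\tilde D$ is the gap matrix of a circular function $\tilde f$ that agrees with $f$ on $\emptyset$ and $\Omega$. Let $g$ be $\tilde f$ with every maximal sequence of unmarked elements outside $I$ merged. The first and last gap of every run remain gaps of $g$, and $I$ is still a zone.

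\paragraph{Recursive construction.}
We first compute $g/\Pi$. If $s<6$, then $g$ has constantly many elements and we use brute force with Lemma~\ref{L:circ}(a).

Otherwise, call a subinterval of $I$ \emph{closed} if it splits no pair. Take a minimal closed $I'$ with $|I'|\ge s/3$. It is either a pair around a smaller closed interval or a concatenation of two smaller closed intervals, so $|I'|\le2s/3$. Recursively eliminate the blocks in the zone $I'$. If $I'$ had no survivor, then $I\setminus I'$ is now a zone for the other blocks, and one more recursive call finishes. If $I'$ had a survivor, then no pair encloses $I'$. The parts of $I$ before and after $I'$ are then zones, and two more calls finish.

We now recover $f/\Pi$. Let $Z\subseteq\Omega$ have at most one outer start $a$ and at most one outer end $b$. Form $\hat Z$ by sliding these within their runs to gaps $\hat a,\hat b$ of $g$. If both exist, the smaller goes to the first gap of its run and the larger to the last gap of its run, so their order is kept. If only one exists, it goes to the first gap of its run. Put
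\[
\gamma=(D[a,0]-D[\hat a,0])+(D[0,b]-D[0,\hat b]),
\]
omitting the term of a missing endpoint. Sliding lowers the $\tilde D$-cost of every matching from starts to ends by exactly $\gamma$. Hence $\tilde f(Z)=g(\hat Z)+\gamma$.

A matching costs the same under $D$ and $\tilde D$ unless it matches $a$ to $b$. Let $Z_0$ be $Z$ with the elements outside $I$ between $a$ and $b$ complemented. Since $\tilde D\ge D$,
\begin{equation}\label{E:back}
f(Z)=\min\bigl(g(\hat Z)+\gamma,\ g(Z_0)+D[a,b]\bigr),
\end{equation}
where the second term is present only if both $a$ and $b$ exist.

Take $Z=J\cup Y$, where $J$ is an interval of survivors and $Y$ is a union of blocks. The gaps $a$ and $b$ do not depend on $Y$. Minimizing over $Y$ shows that \eqref{E:back} also holds with $f/\Pi$, $g/\Pi$, $J$ in place of $f$, $g$, $Z$. Both $\hat J$ and $J_0$ are intervals. So we can evaluate $f/\Pi$ on any interval in logarithmic time, and from these values we recover its encoding.

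\paragraph{Size analysis.}
The function $g$ has at most $5s+3$ elements. Its nonzero density entries between non-neighbors all lie in rows or columns of $I$, and so sum to at most $2s$. Thus $\|g\|=O(s)$.

Next we show that $\|f/\Pi\|\le3\|f\|$. Assume there are at least four survivors, since otherwise $\rho$ vanishes for $f/\Pi$. Telescoping gives
\[
\rho(i)=\mu_i(\{i+1\})-\mu_i(\Omega\setminus\{i-1,i\}).
\]
If $i+1$ survives, then by \eqref{E:marg} elimination does not increase the first term. If it does not survive, then it is unit, and the new first term is at most $\mu_i(\emptyset)=\mu_i(\{i+1\})+P[i,i+1]\le\mu_i(\{i+1\})+1$. Symmetrically, the second term drops by at most one. So each $\rho(i)$ grows by at most two, and the bound follows. In particular, the inputs of all three recursive calls have size $O(s)$.

\paragraph{Time analysis.}
A call spends $O(\|f\|\log^2\|f\|)$ time outside its recursive calls. Their zones are disjoint and have at most $2s/3$ elements each. So there are $O(\log s)$ levels, each costing $O(s\log^2s)$. One level multiplies the stored numbers by at most a constant and adds a polynomial term, so all numbers stay polynomially bounded. This proves Lemma~\ref{L:elim}.

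\subsection{The annulus case}

A \EMPH{rectangle} is a unit circular function $F$ whose ground set reads, clockwise,
\[
B_1,\ r_1,\dots,r_\ell,\ B_2,\ l_\ell,\dots,l_1 .
\]
The nonempty intervals $B_1$ and $B_2$ are its top and bottom, and $\ell$ is its \EMPH{seam length}. Put $B=B_1\cup B_2$, $c_i=|B_i|$, and $c=c_1+c_2$. Let $F^\circ$ be the function on $B$ obtained by eliminating all pairs $\{l_q,r_q\}$. These pairs have no zone, and $F^\circ$ need not be circular.

\begin{lemma}\label{L:seam}
Given a rectangle $F$, one can compute in $O((c+\ell)\log^5(c+\ell))$ time a rectangle $F_*$ with the same top and bottom and with seam length at most $8c$, such that $F_*^\circ=F^\circ$.
\end{lemma}

We will compare the two functions through their bases. A base is \EMPH{balanced} for a family of disjoint pairs if it sums to zero on each pair.

\begin{lemma}\label{L:bal}
Let $f$ be submodular with $f(\emptyset)=f(\Omega)=0$. Let $\Pi$ consist of pairs, let $T$ be the set of survivors, and let $g=f/\Pi$. Then $f$ has a balanced base if and only if $g(\emptyset)=g(T)=0$. In that case the bases of $g$ are exactly the restrictions to $T$ of the balanced bases of $f$.
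\end{lemma}

\begin{proof}
If $x$ is balanced, then $x(X)=x(X\cup Y)\le f(X\cup Y)$ for all $X\subseteq T$ and all unions $Y$ of pairs. Also $x(T)=0$. So $g(\emptyset)=g(T)=0$, and $x$ restricts to a base of $g$.

Conversely, suppose $g(\emptyset)=g(T)=0$ and let $y$ be a base of $g$. The function $h(Y)=\min_{X\subseteq T}(f(X\cup Y)-y(X))$ on $\Omega\setminus T$ is submodular. It is nonnegative on unions of pairs and zero on $\emptyset$ and $\Omega\setminus T$. For a weight vector $\lambda$ that is constant on pairs, the greedy theorem applied to the level sets of $\lambda$ gives a base $z$ of $h$ with $\lambda\cdot z\ge0$. By hyperplane separation, some base $z$ of $h$ is balanced. Then $(y,z)$ is a balanced base of $f$.
\end{proof}

\paragraph{Normalization.}
For a set $Y$ of seam pairs write $F(X,Y)$ for the value on the union of $X$ and these pairs. Let $Y_0$ minimize $F(\emptyset,\cdot)$ and let $Y_1$ minimize $F(B,\cdot)$. To find either one, first fix the elements of $B$. Then the upper half and the lower half of the pairs are both zones. Eliminate the lower half and recursively find the best choice for the upper half. Fix that choice and recurse on the lower half. By Lemma~\ref{L:elim} this takes $O((c+\ell)\log^4(c+\ell))$ time.

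By submodularity we may replace $Y_0,Y_1$ by their intersection and union, so $Y_0\subseteq Y_1$. Submodularity also gives $F(X,(Y\cup Y_0)\cap Y_1)\le F(X,Y)$ for all $X$ and $Y$. So we fix the pairs of $Y_0$ in and the pairs outside $Y_1$ out, and $F^\circ$ does not change. Now $F^\circ(\emptyset)=F(\emptyset)$ and $F^\circ(B)=F(\Omega)$. We subtract a constant and a linear function on $B$, to be added back at the end, so that these values are zero. By Lemma~\ref{L:bal}, the bases of $F^\circ$ are now the restrictions of the balanced bases of $F$.

\paragraph{The strip.}
Regard the gap matrix of $F$ as a complete weighted digraph. Take one copy for every integer, and identify the $\ell+1$ gaps on the right side of each copy with those on the left side of the next. This is the \EMPH{strip} of $F$. Number its top gaps $a\in\mathbb Z$ and its bottom gaps $\ul b$, for $b\in\mathbb Z$, from left to right. Copy $t$ begins at $tc_1$ and $\ul{tc_2}$. We call these the \emph{boundary gaps}, and order them cyclically by going right along the top and then left along the bottom.

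Balanced bases of $F$ correspond to feasible potentials of the strip that increase by one fixed amount from each copy to the next. So the strip has no negative cycle. Let $d$ denote its distances.

Let $y\in\mathbb R^B$ with $y(B)=0$. Let $p$ be a function on the boundary gaps whose clockwise increments are given by $y$ in every copy. It is unique up to one additive constant on each of the two lines, and it increases by $y(B_1)$ per copy on both. Put $\bar d(u,v)=d(u,v)+p(u)-p(v)$. We claim that $y$ extends to a balanced base if and only if
\begin{align}
\bar d(u,v)&\ge0&&\text{for all $u,v$ on the same line, and}\label{E:same}\\
\bar d(a,\ul b)+\bar d(\ul{b'},a')&\ge0&&\text{for all $a,a',b,b'$.}\label{E:cross}
\end{align}
Necessity is clear. Conversely, \eqref{E:cross} lets us choose the two constants so that $\bar d\ge0$ everywhere. Then $p(v)=\inf_u(p(u)+d(u,v))$, over boundary gaps $u$, extends $p$ to the whole strip. The extension is finite and feasible, and increases by $y(B_1)$ per copy. This argument applies to every rectangle that vanishes on $\emptyset$ and $\Omega$ and whose strip has no negative cycle.

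\paragraph{Computing distances in the strip.}
A finite chain of copies has a feasible potential. Add its copies one at a time, each time eliminating the pairs between two facing sides, which form a zone. By Lemma~\ref{L:bal}, the gap matrix of the resulting circular function consists of the distances in the chain.

Let $E_t$ be the matrix of distances among the left-side gaps of a chain of $t$ copies. Then $E_{t+1}\le E_t$, and $E_{t+1}$ is determined by $E_t$. Also $E_t[u,v]\ge-E_1[v,u]\ge E_1[u,v]-\ell$, because the side elements are unit. So $E_t$ is constant for $t\ge(\ell+1)^3$, and the same holds on the right. Padding a chain with $(\ell+1)^3$ copies at both ends therefore gives the true distances $d$ inside it.

It follows that the restriction of $d$ to any finite set of boundary gaps is a gap matrix, and satisfies \eqref{E:monge}. When we take all boundary gaps of some consecutive copies, we call the corresponding function a \EMPH{window}. Its elements are the top and bottom elements of those copies, and two merged elements $L$ and $R$ that stand for everything to the left and to the right.

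Suppose the chosen gaps lie in $O(1)$ copies with indices $O(\ell+1)$. Then we can compute the restriction in $O((c+\ell)\log^4(c+\ell))$ time. Build each stretch of unchosen copies by repeated doubling, always merging its top into one element and its bottom into one element. This takes logarithmically many calls to Lemma~\ref{L:elim}, each with $O(c+\ell)$ elements of which $O(1)$ are not unit.

\paragraph{Twisting.}
Define
\begin{gather*}
\sigma(a,b)=d(a,\ul{b+c_2})-d(a,\ul b),\qquad \sigma'(a,b)=d(\ul{b+c_2},a)-d(\ul b,a),\\
m(j)=d(0,\ul{jc_2})+d(\ul{jc_2},0).
\end{gather*}
By \eqref{E:monge}, $\sigma$ is nonincreasing in $a$. By periodicity $\sigma(a,b)=d(a-c_1,\ul b)-d(a,\ul b)$, so $\sigma$ is also nondecreasing in $b$. The same holds for $\sigma'$. Since $m(j+1)-m(j)=(\sigma+\sigma')(0,jc_2)$, the function $m(\cdot)$ is convex.

Its values are nonnegative integers, and $m(0)\le\ell$. So it has a minimizer $j$ with $|j|\le\ell$, which we find by binary search. Renumber the bottom line so that this minimizer becomes $0$. This affects neither the periodicity of $d$ nor conditions \eqref{E:same} and \eqref{E:cross}. From now on copies and windows refer to the new numbering, and $m=m(0)\le\ell$.

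\paragraph{Strands.}
A \EMPH{strand} is a pair $(i,j)$ of top or bottom elements of the strip at which the density of $d$ is one. We call $i$ its tail and $j$ its head. Its \EMPH{span} is the copy of $j$ minus the copy of $i$. The set of strands is periodic.

Merging everything on either side of the cut between two consecutive copies leaves two elements of width $m$. So the density crossing a cut is exactly $m$ in each direction. An element of width one cannot send its density to $R$ in all windows, for then infinitely many of its translates would cross one cut. The same goes for $L$, and for incoming density. Hence every element of width one is the tail of exactly one strand and the head of exactly one.

Counting translates across a cut shows that the positive spans of the strands with tail in one copy sum to at most $m$. So do the absolute values of the negative spans. In particular, no span exceeds $\ell$ in absolute value.

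Call a strand \emph{long} if its span is at least $6$ in absolute value. Its \emph{type} consists of the line of its tail, the line of its head, and the sign of its span. Restrict $d$ to the boundary gaps of copies $-5,\dots,5$ and $\pm(\ell+6)$. For each element of copy $0$, this reveals its strands that are not long and the types of those that are.

We define the \emph{new strands} as follows. Keep all strands that are not long. For each type, match the tails of that type in copy $0$ arbitrarily with the heads of that type in copy $6$ or $-6$, according to the sign. Extend periodically, and set $m_*=\min(m,8c)$. The number of new strands crossing a cut in one direction is at most $\min(m,6c)\le m_*$.

\paragraph{The new rectangle.}
Add \emph{free} strands, infinite at both ends, so that exactly $m_*$ strands cross every cut in each direction. At a cut, order the strands of each direction as follows. First come those with tail on the top, nearest tail first. Then come the free ones, in a fixed order. Last come those with tail on the bottom, farthest tail first. Two strands have the same relative order at all cuts they both cross.

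Route the $q$th strand of each direction through position $q$ of the cut. The parts of the strands inside one copy then form a partial permutation matrix on $B$ and $l_1,\dots,l_{m_*},r_1,\dots,r_{m_*}$, with equal row and column sums. By Lemma~\ref{L:circ}(b) there is a rectangle $F_*$ with this density and
\[
F_*(\emptyset)=0,\qquad F_*(\{r_q\})=1,\qquad F_*(\{l_q\})=0,\qquad F_*(\{i\})=d(i^-,i^+)\quad(i\in B).
\]
Here $i^-$ and $i^+$ are the gaps before and after $i$.

We check that $F_*(\Omega)=0$. Merge the two sides of $F_*$ into elements $L$ and $R$, and compare with the one-copy window of the old strip, whose value on its ground set is zero. The singleton values on $B$ agree. The singleton values of $L$ and $R$ sum to $m_*$ instead of $m$. The densities agree except at $(L,R)$ and $(R,L)$, where they are smaller by $m-m_*$. Exactly one of these two entries occurs in \eqref{E:tele}, so the differences cancel.

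\begin{lemma}\label{L:real}
The strip of $F_*$ has no negative cycle, its distances within a copy are given by the gap matrix of $F_*$, and its strands are the new strands.
\end{lemma}

\begin{proof}
We show by induction that a finite chain has no negative cycle, preserves the distances within its copies, and has as its density the parts of the strands inside it. Let $A$ be the gap matrix of a chain and $A'$ that of the next copy. Number their common gaps $0,\dots,m_*$ from the top.

Neither density has a nonzero entry between two elements of the common side. So in both matrices, moving along that side costs $1$ per step down and $0$ per step up. Any excursion into one part can thus be replaced by an arc of the other. Hence gluing creates no negative cycle and changes no distance within either part. Moreover, the distance from a gap $u$ of $A$ to a gap $v$ of $A'$ is $\min_q(A[u,q]+A'[q,v])$.

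Move $u$ counterclockwise around $A$, starting from the top common gap. The difference $A[u,q]-A[u,q-1]$ starts at $1$, and drops to $0$ when $u$ passes the point where the $q$th rightward strand begins in $A$. By our ordering, these points are passed in the order $q=1,2,\dots$. If $\nu(u)$ of them have been passed, the difference is $0$ for $q\le\nu(u)$ and $1$ for $q>\nu(u)$. On the other hand, $A'[q,v]-A'[q-1,v]\in\{-1,0\}$. So the minimum is attained at $q=\nu(u)$, and equals
\[
A[u,0]+A'[\nu(u),v].
\]
The density of this matrix is that of $A'$ with row $q$ moved to the beginning of the $q$th rightward strand. Thus the two parts of each rightward strand are joined. Leftward strands are symmetric.
\end{proof}

\paragraph{Correctness.}
We show that \eqref{E:same} and \eqref{E:cross} have the same solutions $y$ in the old strip and in the new one. Consider the windows of copies $-2,\dots,3$. No long strand has both ends there, so the two densities agree except at $(L,R)$ and $(R,L)$. By \eqref{E:tele}, inside this window the distances along one line are the same in both strips, and every sum $d(a,\ul b)+d(\ul{b'},a')$ is smaller by exactly $m-m_*$ in the new strip. Applying this to $m(-1),m(0),m(1)$ shows that $0$ minimizes the convex function $m(\cdot)$ in both strips.

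First consider \eqref{E:same} for top gaps $a<a'$. By \eqref{E:tele},
\[
\bar d(a,a')=\sum_{a<i\le a'}\bar d(i-1,i)-\#\{\text{rightward strands with both ends in }(a,a']\}.
\]
Let $\eta$ be the sum of $\bar d(i-1,i)$ over one copy, minus the number of rightward top-to-top strands per copy. For $a'-a\ge c_1$ we get $\bar d(a,a')\ge\bar d(a,a'-c_1)+\eta$, with equality when $a'-a$ is large. So these constraints hold if and only if $\eta\ge0$ and those with $a'-a<c_1$ hold. The number $\eta$ is the same in both strips because types were preserved, and the short constraints can be translated into the window. The other direction and the bottom line are symmetric. So \eqref{E:same} has the same solutions in both strips.

Now assume \eqref{E:same} and consider \eqref{E:cross} in either strip. Each of its two terms is invariant under translation by one copy, so assume $0\le a<c_1$ and $a\le a'<a+c_1$. If $b'\le b$, then \eqref{E:monge} gives
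\[
\bar d(a,\ul b)+\bar d(\ul{b'},a')\ \ge\ \bar d(a,a')+\bar d(\ul{b'},\ul b)\ \ge\ 0 .
\]
If $b'\ge b+c_2$, the same inequality applies after translating the second term one copy to the left. The remaining constraints say that
\[
\Delta(j)=\bar d(a,\ul{b+jc_2})+\bar d(\ul{b'+jc_2},a')\ \ge\ 0
\]
for all integers $j$, where $0\le b<c_2$ and $b<b'<b+c_2$. We have $\Delta(j+1)-\Delta(j)=\sigma(a,b+jc_2)+\sigma'(a',b'+jc_2)$. Monotonicity and periodicity of $\sigma$ and $\sigma'$ yield
\[
m(j-1)-m(j-2)\ \le\ \Delta(j+1)-\Delta(j)\ \le\ m(j+3)-m(j+2).
\]
So $\Delta$ attains its minimum at some $|j|\le2$, where all four gaps lie in the window.

If $m_*=m$, these constraints are identical in the two strips. Otherwise $m>m_*=8c$, and we show that they are redundant in both. For $u,v$ on one line, \eqref{E:same} gives $\bar d(u,v)\le d(u,v)+d(v,u)$, which is at most the number of elements between $u$ and $v$. By the triangle inequality, for $|j|\le2$,
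\[
\Delta(j)\ \ge\ \bar d(0,\ul0)+\bar d(\ul0,0)-2(2c_1+4c_2)\ \ge\ m_*-8c\ =\ 0 .
\]

Thus $F$ and $F_*$ have the same nonempty set of restrictions of balanced bases. By Lemma~\ref{L:bal}, $F^\circ$ and $F_*^\circ$ have the same bases and both vanish on $\emptyset$, so they are equal. The running time is dominated by the binary search for the twist. This proves Lemma~\ref{L:seam}.

\subsection{Combining two emulators}

The boundary darts in a hole are cyclically ordered by the walk along that face. If a piece $S$ has at most one hole, an \EMPH{emulator} of $S$ is an encoding of $f_S$ as a unit circular function in this order. If $S$ has two holes and $c$ boundary darts, an emulator is a rectangle $F$ with $F^\circ=f_S$ and seam length between $1$ and $8c$, whose top and bottom list the two holes in their cyclic orders. Each $f_v$ is submodular and unit. It is circular because every subset of at most three elements is an interval.

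\begin{proof}[Proof of Lemma~\ref{L:main}]
Only the last claim remains. Let $S=S'\cup S''$. Draw the emulator of $S'$ as one vertex whose darts are its elements, with the seam pairs as nested loops. Its faces contain the same cyclic sequences of boundary darts as the holes of $S'$. So whatever is drawn in those holes can be drawn in these faces instead. Do the same for $S''$. With the edges between $S'$ and $S''$, we obtain a connected plane graph on two vertices whose faces contain the same cyclic sequences of boundary darts as the holes of $S$. Eliminating all its edges from the sum of the two functions gives $f_S$.

Choose an edge between the two vertices, with darts $e'$ and $e''$. Insert the cyclic order of the second function, starting at $e''$, right after $e'$. The sum is unit and circular in this order, by Lemma~\ref{L:closed}. Cancel $e'$ and $e''$, which contracts the edge. Then repeatedly cancel any loop whose two darts are consecutive. The cancelled pairs have a zone: read the order starting at a survivor, or anywhere if there is none. Eliminate them by Lemma~\ref{L:elim}.

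The faces of the remaining one-vertex graph form a tree whose edges are the remaining loops. If no loop remains, we have an emulator of $S$. Otherwise every leaf of this tree contains a boundary dart. Since $S$ has at most two holes, the tree is a path with the holes at its ends, and our function is a rectangle. Apply Lemma~\ref{L:seam}. If the seam becomes empty, add one pair on which the function does not depend.
\end{proof}

\section{Dynamic Matching in Planar Graphs}\label{S:dyn}

It remains to organize the changing graph into a shallow hierarchy of pieces with small boundaries. We first reduce to bounded degree, and then obtain the pieces from a spanning forest.

\paragraph{Embedding.}
Holm and Rotenberg~\cite{HR} deterministically maintain an embedding of an initially edgeless planar graph in $O(\log^3n)$ amortized time per update. The neighbors of a dart in the rotation at its vertex can be queried in polylogarithmic time. Apart from the inserted or deleted edge, their embedding changes only by \emph{flips}. A flip cuts the graph at $O(1)$ specified corners of an articulation vertex or a separation pair. It then reattaches the part that was cut off, reflected or moved to another corner of the same vertex. Each flip is performed explicitly, so an update causes polylogarithmically many flips, amortized.

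\paragraph{Degree reduction.}
Replace every vertex $v$ of $G$ of degree $d_v\ge1$ by a path $v_1u_1v_2\cdots u_{d_v-1}v_{d_v}$. Attach the edges of $v$ to $v_1,\dots,v_{d_v}$ in rotation order, all on one side of the path. The resulting graph $H$ is plane and bipartite, with maximum degree three and $O(n)$ vertices.

The matching number of $H$ exceeds that of $G$ by exactly $\sum_v(d_v-1)$. Indeed, a path minus any one $v_i$ has a perfect matching, so every matching of $G$ extends by this many edges. Conversely, if a matching of $H$ uses $t$ edges of $G$ at the path of $v$, it uses at most $\min(d_v-1,d_v-t)$ edges of the path. Discarding the path edges and all but one of the $t$ others loses at most $d_v-1$ edges.

An insertion, deletion, or flip cuts the rotations of at most two vertices of $G$ into $O(1)$ intervals and reassembles them. We cut and rejoin their paths accordingly. This creates or deletes $O(1)$ vertices and edges of $H$, and we call it a \EMPH{local change}. The endpoints of these edges are \EMPH{touched}. On every connected subgraph of untouched vertices, the rotations are either all kept or all reversed.

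\paragraph{Pieces.}
We work in phases of $\lceil\sqrt n\rceil$ local changes. At the start of a phase, split $H$ recursively with planar separators~\cite{LT}. Since degrees are bounded, a set of $s$ vertices is split into two parts of size at most $2s/3$ by cutting $O(\sqrt s)$ edges. An edge cut at depth $t$ of the recursion gets weight $-t\le0$. An edge created during the phase gets weight $1$.

Let $T$ be a minimum spanning forest of $H$. Frederickson's algorithm~\cite{Fre85} maintains it in $O(\sqrt n)$ time per edge update, with at most one link and one cut. The next lemma adapts the recursive-bisection construction of low-congestion trees (see Kolman~\cite{Kol}).

\begin{lemma}\label{L:cong}
At all times, every edge of $T$ lies on the tree paths of $O(\sqrt n)$ edges of $H$.
\end{lemma}

\begin{proof}
Fix $e\in T$. Only $O(\sqrt n)$ edges are created in a phase. Consider an older edge whose tree path contains $e$, and say it was cut when the set $W$ was split at depth $t$. Every edge on its tree path has weight at most $-t$, and no such edge leaves $W$. So $e$ lies inside $W$. The sets containing $e$ have geometrically decreasing sizes, so their cuts have $O(\sqrt n)$ edges in total.
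\end{proof}

We maintain a topology tree~\cite{Fre97} for each tree of $T$. This is a hierarchy of $O(\log n)$ partitions into subtrees, called \EMPH{clusters}, ranging from single vertices to the whole tree. Every cluster above the lowest level is the union of one or two clusters of the level below. Every cluster with more than one vertex is left by at most two edges of $T$. A link or cut takes $O(\log n)$ time and changes $O(\log n)$ clusters.

Let $S$ be a cluster with more than one vertex. The rest of its component is spanned by at most two subtrees, and each of them lies in one face of $H[S]$. So $S$ is a piece, whatever the current embedding is. The tree path of an edge leaving $S$ uses one of the tree edges leaving $S$. By Lemma~\ref{L:cong}, $S$ has $O(\sqrt n)$ boundary darts.

\subsection{The construction}

Every cluster stores an emulator. It also records one of its vertices of degree three, if there is one, with the rotation of that vertex at the time the emulator was computed. At the start of a phase we compute all emulators bottom-up by Lemma~\ref{L:main}. A local change is handled as follows.
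\begin{enumerate}
\item Update $H$, the forest $T$, and the topology trees.
\item Visit, bottom-up, every cluster that is new or contains a touched vertex, and compute its emulator from those of its children by Lemma~\ref{L:main}. Before using a child, compare its recorded rotation with the current one. If they differ, use the child's emulator with its cyclic order reversed.
\end{enumerate}
A cluster that is not visited keeps its function $f_S$. It is connected and untouched, so its embedding is either unchanged or reflected, and the comparison tells which. If it has no vertex of degree three, its rotations cannot change. Thus all inputs to Lemma~\ref{L:main} are valid emulators.

A root cluster has empty boundary, and its emulator is a single number, the matching number of its component. We maintain the sum of these numbers minus $\sum_v(d_v-1)$. This is the matching number of $G$.

\subsection{Space analysis}

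The clusters of one level are disjoint, so they have $O(n)$ boundary darts in total. By Lemma~\ref{L:main}, the emulators take $O(n)$ space per level and $O(n\log n)$ space overall.

\subsection{Time analysis}

A local change visits $O(\log n)$ clusters. Each takes $O(\sqrt n\log^5n)$ time by Lemmas~\ref{L:main} and~\ref{L:cong}. Starting a phase takes $O(n\log^5n)$ time per level, which amortizes to $O(\sqrt n\log^6n)$ per local change. An update of $G$ causes polylogarithmically many local changes, amortized. This proves Theorem~\ref{T:main}.

\end{document}
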